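\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\by}{\mathbf y}
\newcommand{\dtau}{\partial_\tau}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\us}{u^{\sharp}}
\newcommand{\ut}{\widetilde u}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\ddiv}{div}

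\title{Mach- and viscosity-robust Lagrangian space--time DG method\\ for flows with a free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We analyze a space--time finite element method whose mesh moves with the computed velocity, for compressible flow with a free boundary in two and three dimensions. The model covers the Euler and Navier--Stokes equations and non-resistive magnetohydrodynamics. For smooth solutions satisfying the Rayleigh--Taylor sign condition, we prove that the method of degree $k\ge3$ in space and $\ell\ge2$ in time is well posed and converges with order $h^k+\tau^{\ell+1}$ whenever $\tau\le ch$. Lower degrees in time are covered under a stronger step restriction. The constants depend on the smoothness of the solution, but not otherwise on the viscosity or the speed of sound, and the inviscid and incompressible cases are included. The method evaluates a non-stiff part of the pressure pointwise. We show that, without this part, its linearization about a fluid at rest has modes that grow like $\exp(ct/\sqrt h)$.
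\end{abstract}

\section{Introduction}\label{sec:intro}
This work is about the convergence of moving-mesh finite element methods when the motion of the domain is itself an unknown and neither viscosity nor a bounded speed of sound can be relied on.

\paragraph{The Lagrangian setting for moving domains.}
Let $d\in\{2,3\}$, and let $\Omega_0$ be a bounded connected domain with smooth boundary $\Gamma_0$ and outer normal $n_0$. It may lie in $\R^d$ or in a horizontally periodic space, in which case all displacements are periodic. At time $t\in[0,T]$ the fluid occupies $\Omega(t)=X(\Omega_0,t)$, where $X(\cdot,0)=\id$. We take the particle flow $X$ as the arbitrary Lagrangian--Eulerian (ALE) map.

All fields are regarded as functions of $(y,t)\in\Omega_0\times[0,T]$. A dot denotes the time derivative at fixed $y$, and $\nabla$ is the gradient in $y$. Derivatives in the physical variable $x=X(y,t)$ carry the subscript $x$. Given an initial density $\rho_0>0$ and an initial magnetic field $b$ with $\ddiv b=0$ and $b\cdot n_0=0$, we set
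\begin{equation}\label{eq:kin}
F:=\nabla X,\qquad J:=\det F,\qquad A:=\cof F=JF^{-\top},\qquad \rho:=\rho_0/J,\qquad B:=Fb/J .
\end{equation}
The density $\rho$ then solves the continuity equation. The magnetic field $B$ is the contravariant Piola transform of $b$, so it is solenoidal and solves the ideal induction equation; see \cite[\S2.1]{BGH}. The case $b=0$ is ordinary fluid dynamics.

\paragraph{Model problem.}
Let $\nu\in[0,1]$ be the viscosity, $\kappa\in[0,1]$ a compressibility parameter, $f(x,t)$ a body force, and $\Pi(y,J)$ a pressure law that decreases strictly in $J$. With $\DD(u)$ the symmetric part of $\nabla_xu$ and $n$ the outer normal of $\Omega(t)$, we consider
\begin{subequations}\label{eq:model}
\begin{alignat}{2}
\dot X=u,\qquad \rho\dot u-\ddiv_x(2\nu\DD(u))+\nabla_xP-(B\cdot\nabla_x)B&=\rho f&\quad&\text{in }\Omega(t),\\
P=p+\Pi(y,J)+\tfrac12|B|^2,\qquad \kappa p&=\Pi(y,J)&&\text{in }\Omega(t),\label{eq:eos}\\
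(2\nu\DD(u)-PI)n&=0&&\text{on }\partial\Omega(t).\label{eq:bc}
\end{alignat}
\end{subequations}
For $\kappa>0$, the gas pressure is $(1+\kappa^{-1})\Pi$, and \eqref{eq:eos} splits it into a non-stiff part $\Pi$ and a stiff part $p$. Any given pressure law is obtained with $\kappa=1$, and $\kappa\to0$ is the limit of small Mach number. The dependence of $\Pi$ on $y$ accounts for an entropy carried by the particles; viscous heating is neglected. For instance, $\Pi=\theta(y)J^{-\gamma}-1$ describes a polytropic gas under a constant exterior pressure. For $\kappa=0$, we require $\Pi(y,1)=0$. Then \eqref{eq:eos} says that $J=1$, and $p$ is the pressure of an incompressible fluid.

\paragraph{Previous works.}
The results closest to ours fall into four groups.
\begin{enumerate}[label=\emph{\roman*)},itemsep=1pt,topsep=2pt]
\item \emph{Prescribed domain motion.} Discontinuous Galerkin (DG) time stepping of arbitrary order was analyzed in the ALE setting by Bonito, Kyza, and Nochetto \cite{BKN}. Beir\~ao da Veiga, G\'omez, and Haile \cite{BGH} combined it with Piola-mapped velocity spaces to obtain a pressure-robust method for the Stokes equations. Their estimates are uniform in $\nu$ for degrees $\ell\le1$ in time. That paper is our starting point.
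\item \emph{Unknown motion, viscous incompressible flow.} Li, Ma, and Qiu \cite{LMQ} proved convergence of a semidiscrete ALE method for two-phase Navier--Stokes flow. Bai, Garcke, and Veerapaneni \cite{BGV} treated two-phase Stokes flow with surface tension, for $k\ge3$ and $\tau\lesssim h^k$. Both analyses use a fixed positive viscosity to control the mesh.
\item \emph{Lagrangian hydrodynamics.} Moving-mesh methods for all flow speeds go back to \cite{HAC}. High-order Lagrangian finite elements are in wide use \cite{DKR}, and variational Lagrangian schemes exist for ideal magnetohydrodynamics \cite{Newcomb,ZQBB}. In more than one dimension we know of consistency results, such as \cite{Despres}, but of no error estimate for such methods. The estimates for nonlinear elastic waves in \cite{Makridakis} need a coercivity property that fluids lack.
\item \emph{Other discretizations of inviscid flow.} Convergence is known for particle methods in a fixed container \cite{GM,GMN}, and for a boundary integral method for two-dimensional irrotational water waves \cite{BHL}.
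\end{enumerate}

\paragraph{A specific challenge.}
A fluid does not resist shear. Its energy controls the errors in $J$ and $Fb$, but not the gradient of the mesh error $e=X_h-X$. That gradient nevertheless enters every discrete form, and removing it with an inverse inequality produces a Gronwall factor $\exp(Ct/h)$. In the continuous problem the dangerous terms cancel, because the equations are invariant under a relabelling of the particles. A finite element space does not have this symmetry.

Small Mach numbers add a second obstacle. To avoid locking, the volume constraint has to be imposed weakly. On a prescribed mesh, this costs pressure-robustness. On a Lagrangian mesh it can cost stability, as Section~\ref{sec:instab} shows.

\paragraph{Present contribution.}
We use Taylor--Hood elements in space and DG with Radau quadrature in time. The stiff pressure $p$ is a mixed unknown, while $\Pi$ and $B$ are evaluated pointwise from the discrete flow map.
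\begin{itemize}[itemsep=1pt,topsep=2pt]
\item Theorem~\ref{thm:main} shows that the discrete solution exists on $[0,T]$, that it is locally unique, and that its mesh does not tangle. The errors in velocity, position, density, magnetic field, and free surface are $O(h^k+\tau^{\ell+1})$. To our knowledge, this is the first convergence theorem for a multidimensional Lagrangian finite element method for the compressible Euler equations or ideal magnetohydrodynamics, even at a fixed speed of sound.
\item The error constant and the step restriction are uniform in $(\kappa,\nu)\in[0,1]^2$, for every degree in time. In particular, the stiff speed of sound imposes no CFL condition.
\item Proposition~\ref{prop:instab} shows that the pointwise part of the pressure cannot be omitted, even for an incompressible fluid, where it vanishes on the exact solution.
\end{itemize}
The main idea is to compare the discrete velocity with $u+(\nabla_xu)e$ rather than with $u$. This is Alinhac's good unknown \cite{Alinhac}, a standard tool for free-boundary problems. It does not belong to the finite element space. However, by superapproximation \cite{NS}, its distance from that space in $H^1$ is controlled by the $L^2$ norm of $e$, so that no derivative is lost. The pointwise pressure plays the role of the subzonal pressures of Caramana and Shashkov \cite{CS}.

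\paragraph{Structure of the article.}
Section~\ref{sec:maps} contains the weak formulation and three lemmas on perturbed flow maps. The method is defined in Section~\ref{sec:method}. Section~\ref{sec:stab} establishes its solvability on one time slab, and Section~\ref{sec:conv} proves the error estimate. Section~\ref{sec:instab} gives the instability result. The paper is theoretical and reports no computations.

\section{Notation and maps}\label{sec:maps}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega_0)$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_\Gamma$ for those of $L^2(\Gamma_0)$. The norms of $H^1(\Omega_0)$ and $L^\infty(\Omega_0)$ are $\|\cdot\|_1$ and $\|\cdot\|_\infty$.

\subsection{Weak formulation}
Set $G:=Fb$ and $s:=(J,G)$, and define
\[
W(y,s):=-\int_1^J\Pi(y,j)\,dj+\frac{|G|^2}{2J},\qquad
\cS v:=\big(A:\nabla v,\ (\nabla v)b\big),\qquad
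\cV(X;w,v):=2(J\,\DD_Xw,\DD_Xv),
\]
where $\DD_Xv$ is the symmetric part of $(\nabla v)F^{-1}$. Then $\dot s=\cS u$ and $P=p-\partial_JW$. The Hessian of $W$ in $s$ is positive definite:
\begin{equation}\label{eq:hess}
D^2W(s)\big[(j,m),(j,m)\big]=-\partial_J\Pi\,j^2+J^{-1}|m-Bj|^2 .
\end{equation}
Define $\alpha>0$ by $\alpha(y,\Pi(y,j))=-1/\partial_J\Pi(y,j)$. From now on we omit the argument $y$ of $W$ and $\alpha$. A smooth solution of \eqref{eq:model} satisfies
\begin{subequations}\label{eq:weak}
\begin{align}
(\rho_0\dot u,v)+(DW(s),\cS v)-(p,A:\nabla v)+\nu\cV(X;u,v)&=(\rho_0f(X,t),v)\qquad\forall v\in H^1(\Omega_0)^d,\label{eq:weak1}\\
\kappa\,\alpha(\kappa p)\,\dot p+\dot J&=0 .\label{eq:weak2}
\end{align}
\end{subequations}
On $\Gamma_0$ we have $n=N/|N|$ with $N:=An_0$. Let $k\ge3$ and $\ell\ge0$ be the degrees used below.

\begin{assumption}[Regularity and sign condition]\label{asm}
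There are a constant $C_*\ge1$ and a splitting $P=P^0+\nu P^1$, with $P^0=0$ on $\Gamma_0$, such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=2pt]
\item $\rho_0\ge C_*^{-1}$, $C_*^{-1}\le J\le C_*$, and $-\partial_J\Pi\ge C_*^{-1}$ on $\overline{\Omega_0}\times[(2C_*)^{-1},2C_*]$;
\item the $C^{k+\ell+4}$ norms of $X-\id$, $p$, $P^0$, $P^1$, $\rho_0$, $b$, and $\Pi$ (on the set in (i)) are at most $C_*$, as are the Lipschitz constants of $f(\cdot,t)$ and $X(\cdot,t)^{-1}$;
\item with $g:=F^{-\top}\nabla P^0$, the function $a:=-g\cdot n$ satisfies $a\ge C_*^{-1}$ on $\Gamma_0$.
\end{enumerate}
\end{assumption}

Since $P^0$ vanishes on $\Gamma_0$, we have $g=-an$ there.

\begin{remark}[On Assumption~\ref{asm}]
For $\nu=0$, condition (iii) is the Rayleigh--Taylor sign condition, without which the incompressible problem can be ill posed \cite{Ebin}. For $\nu>0$, \eqref{eq:bc} gives $P=2\nu\,n\cdot\DD(u)n$ on $\Gamma_0$. A splitting as above then exists whenever $-n\cdot\nabla_xP\ge c-C\nu$ with $c>0$: extend $2n\cdot\DD(u)n$ smoothly and subtract a large multiple of a defining function of $\Omega_0$ to obtain $P^1$.

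For the existence of smooth inviscid solutions see \cite{Lindblad,TW}, and for bounds uniform in $\kappa$ with well-prepared data see \cite{LL}. As in \cite{BGH}, robustness in $\nu$ means that the constants depend on $\nu$ only through norms of the solution. Boundary layers may make these norms grow as $\nu\to0$.
\end{remark}

The notation $\lesssim$ and $O(\cdot)$ hides constants that depend only on $C_*$, $T$, $\Omega_0$, $k$, $\ell$, and the mesh constants of Section~\ref{sec:method}. They never depend on $h$, the time steps, $\kappa$, or $\nu$.

\subsection{Perturbations of the flow map}
Let $X_h=X+e$ be continuous and piecewise smooth in $y$, and $C^1$ in $t$, with $\|\nabla e\|_\infty$ sufficiently small. The symbols $F_h$, $J_h$, $A_h$, $G_h$, $s_h$, $\cS_h$, $N_h$, $\rho_h$, $B_h$ denote the quantities above with $X_h$ in place of $X$. We put
\[
\zeta:=s_h-s,\qquad \eta:=e\cdot n\ \text{ on }\Gamma_0,\qquad L:=(\nabla u)F^{-1},\qquad \us:=u+Le .
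\]
In the next two lemmas, the point is that the remainders do not contain $\nabla e$.

\begin{lemma}[Shifted velocity]\label{lem:shiftu}
With $((\nabla L)e)_{ij}:=\sum_m(\partial_jL_{im})e_m$, the following identities hold pointwise:
\begin{subequations}
\begin{align}
A_h:\nabla\us&=J_h\tr L+A_h:(\nabla L)e,\label{eq:shift1}\\
\cS_h(\dot X_h-\us)&=\dot\zeta+O(|\zeta|+|e|),\label{eq:shift2}\\
(\dot X_h-\us)\cdot n&=\dot\eta+O(|\eta|)\qquad\text{on }\Gamma_0.\label{eq:shift3}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
Since $\nabla u=LF$, we have $\nabla\us=LF_h+(\nabla L)e$. Together with $A_h:LF_h=J_h\tr L$, this gives \eqref{eq:shift1} and $\cS_h\us=(J_h\tr L,LG_h)+O(|e|)$. Now \eqref{eq:shift2} follows from $\cS_h\dot X_h=\dot s_h$ and $\dot s=(J\tr L,LG)$.

From $\dot N=(\tr L)N-L^\top N$ we get $\dot n=-L^\top n+(n\cdot Ln)n$. Hence $\dot\eta=(\dot e-Le)\cdot n+(n\cdot Ln)\eta$, which is \eqref{eq:shift3}.
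\end{proof}

\begin{lemma}[Shifted pressure]\label{lem:shiftp}
For every Lipschitz field $v$,
\[
\big|(P^0,(A_h-A):\nabla v)+(g\cdot e,A_h:\nabla v)+\langle a\eta,v\cdot N_h\rangle\big|\lesssim(\|e\|+\|\zeta\|)\|v\| .
\]
\end{lemma}
\begin{proof}
The Piola identity $\ddiv(A_h^\top v)=A_h:\nabla v$ holds on each piece where $X_h$ is smooth. The normal component of $A_h^\top v$ is continuous across the interfaces between pieces, because it involves only tangential derivatives of $X_h$. Thus, for Lipschitz $\varphi$,
\[
(\varphi,A_h:\nabla v)=-(A_h\nabla\varphi,v)+\langle\varphi,v\cdot N_h\rangle .
\]
Take $\varphi=P^0+g\cdot e$. Then $\nabla\varphi=F_h^\top g+(\nabla g)^\top e$, so $A_h\nabla\varphi=J_hg+O(|e|)$, and $\varphi=-a\eta$ on $\Gamma_0$. The same formula with $X$ in place of $X_h$ gives $(P^0,A:\nabla v)=-(Jg,v)$. We subtract the two identities and use $|J_h-J|\le|\zeta|$.
\end{proof}

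\begin{lemma}[Boundary term]\label{lem:bdry}
For every Lipschitz field $v$,
\[
\big|\langle a\eta,v\cdot N_h\rangle-\langle a(N_h\cdot n)\eta,v\cdot n\rangle\big|
\lesssim\|v\|_{W^{1,\infty}}\|\eta\|_\Gamma^2+\big(\|e\|_\infty+\|\nabla e\|_\infty^2\big)\|\eta\|_\Gamma\|v\|_\Gamma .
\]
\end{lemma}
\begin{proof}
On $\Gamma_0$, write $v=(v\cdot n)n+F\hat v$ with $\hat v$ tangent to $\Gamma_0$. Since $N_h\cdot F_h\hat v=0$ and $N_h=|N|n+O(|\nabla e|)$,
\[
N_h\cdot F\hat v=-N_h\cdot(\nabla e)\hat v=-|N|\,\hat v\cdot\nabla_{\Gamma_0}\eta+O\big((|e|+|\nabla e|^2)|v|\big).
\]
Integration by parts on the closed surface $\Gamma_0$ gives $\langle a|N|\eta,\hat v\cdot\nabla_{\Gamma_0}\eta\rangle=-\frac12\langle\eta^2,\ddiv_{\Gamma_0}(a|N|\hat v)\rangle$, and the claim follows.
\end{proof}

\section{Description of the method}\label{sec:method}
\subsection{Mesh notation}
We use an exact curved triangulation of $\Omega_0$; see \cite{Bernardi}. It is the image of a shape-regular, quasi-uniform, conforming simplicial mesh of size $h$ under an orientation-preserving map $\mathcal G_h$. This map is uniformly bi-Lipschitz and uniformly bounded in $W^{k+1,\infty}$ on each simplex. We assume that each simplex has a vertex that does not lie on the boundary.

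Let $0=t_0<t_1<\dots<t_{n_T}=T$, $I_n:=(t_{n-1},t_n]$, $\tau_n:=t_n-t_{n-1}$, and $\tau:=\max_n\tau_n$. Denote by $0<c_1<\dots<c_{\ell+1}=1$ and $\beta_i>0$ the nodes and weights of the right Radau rule on $[0,1]$, which is exact for degree $2\ell$. The \emph{nodes} of $I_n$ are $t_{n,i}:=t_{n-1}+c_i\tau_n$.

Suppose that we are given values $\varphi_i$ at the nodes of $I_n$ and an \emph{incoming value} $\varphi^-$ at $t_{n-1}$. We define $\dtau\varphi$ at a node as the derivative of the polynomial of degree $\ell+1$ that interpolates these $\ell+2$ values. For a function of time, the incoming value is its value at the end of the preceding slab.

\subsection{Discrete spaces}
Let $V_h$ and $Q_h$ be the spaces of continuous vector fields and scalar functions whose compositions with $\mathcal G_h$ are piecewise polynomials of degree $k$ and $k-1$, respectively. No boundary conditions are imposed. We write $I_h$ for the Lagrange interpolation onto either space. For smooth $w$ and $\varphi$, and for $v\in V_h$ or $v\in Q_h$,
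\begin{gather}
\|w-I_hw\|_\infty+h\|\nabla(w-I_hw)\|_\infty\lesssim h^{k+1}\|w\|_{C^{k+1}},\qquad\|\varphi-I_h\varphi\|_\infty\lesssim h^k\|\varphi\|_{C^k},\label{eq:interp}\\
h\|v\|_1+h^{1/2}\|v\|_\Gamma+h^{d/2}\|v\|_\infty+h^{1+d/2}\|\nabla v\|_\infty\lesssim\|v\| .\label{eq:inv}
\end{gather}
We also need the superapproximation bound
\begin{equation}\label{eq:super}
\|Mv-I_h(Mv)\|_1\lesssim\|M\|_{W^{1,\infty}}\|v\|\qquad\forall v\in V_h,
\end{equation}
for Lipschitz matrix fields $M$. To prove it, note that on each element the left-hand side does not change when a constant is subtracted from $M$. We may therefore assume $|M|\lesssim h\|M\|_{W^{1,\infty}}$ on that element and apply the local version of \eqref{eq:inv}.

\subsection{Space--time DG method}
The method starts from the incoming values $I_hu(0)$ and $I_hp(0)$. It reads: find $(u_h,p_h)\in\Pp^\ell(I_n;V_h\times Q_h)$, $n=1,\dots,n_T$, such that, with
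\[
X_h(t):=\id+\int_0^tu_h(t')\,dt',
\]
the following equations hold at every node and for all $(v,q)\in V_h\times Q_h$:
\begin{subequations}\label{eq:method}
\begin{align}
(\rho_0\dtau u_h,v)+(DW(s_h),\cS_hv)-(p_h,A_h:\nabla v)+\nu\cV(X_h;u_h,v)&=(\rho_0f(X_h,t),v),\\
\big(\kappa\,\alpha(\kappa p_h)\,\dtau p_h+A_h:\nabla u_h,\ q\big)&=0 .\label{eq:method2}
\end{align}
\end{subequations}
Spatial integrals are taken to be exact. For $\varphi,v\in\Pp^\ell(I_n)$, one has
\[
\tau_n\sum_i\beta_i\,(\dtau\varphi)_i\,v_i=\int_{I_n}\dot\varphi v\,dt+\big(\varphi(t_{n-1}^+)-\varphi^-\big)v(t_{n-1}^+).
\]
Hence \eqref{eq:method} is the DG time discretization of degree $\ell$ with Radau quadrature or, equivalently, the Radau~IIA method; see \cite{MN}.

\begin{remark}[Exact conservation]
The fields $\rho_h=\rho_0/J_h$ and $B_h=F_hb/J_h$ solve the continuity and induction equations with velocity $u_h$ exactly. In particular, $B_h$ is solenoidal at all times and its field lines keep their topology. If $f=0$, taking $v$ constant shows that the total momentum is conserved.
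\end{remark}

\section{Stability analysis}\label{sec:stab}
We set
\[
\eps:=h^k+\tau^{\ell+1},\qquad\delta:=h^{(2d+5)/4},
\]
and we assume from now on that
\begin{equation}\label{eq:cfl}
h\le c_\star,\qquad\tau\le c_\star h,\qquad\eps\le c_\star\delta .
\end{equation}
The constant $c_\star\in(0,1]$ will be decreased finitely many times, and no hidden constant depends on it. Since $k\ge3>(2d+5)/4$, for $\ell\ge2$ the third condition follows from the second once $h$ is small.

\subsection{Preliminary results}
The first two bounds in the next lemma are classical properties of the Radau~IIA method \cite[\S IV.12 and \S IV.14]{HW}. We include the short proofs.

\begin{lemma}[Discrete time derivative]\label{lem:radau}
Let $(\cdot,\cdot)_*$ be a symmetric positive semidefinite bilinear form with seminorm $|\cdot|_*$. With $c,C>0$ depending only on $\ell$,
\begin{subequations}
\begin{align}
\tau_n\textstyle\sum_i\beta_i((\dtau\varphi)_i,\varphi_i)_*&\ge\tfrac12|\varphi_{\ell+1}|_*^2-\tfrac12|\varphi^-|_*^2,\label{eq:R1}\\
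\tau_n\textstyle\sum_i\beta_ic_i^{-1}((\dtau\varphi)_i,\varphi_i)_*&\ge c\max_i|\varphi_i|_*^2-C|\varphi^-|_*^2,\label{eq:R2}\\
\tau_n\max_i|(\dtau\varphi)_i|_*&\le C\big(|\varphi^-|_*+\max_i|\varphi_i|_*\big).\label{eq:R3}
\end{align}
If $\varphi$ is $C^1$ on $\overline{I_n}$ and $\varphi^-=\varphi(t_{n-1})$, then
\begin{equation}\label{eq:R4}
\max_i|(\dtau\varphi)_i-\dot\varphi(t_{n,i})|_*\le C\inf_{\chi\in\Pp^\ell}\ \sup_{I_n}|\dot\varphi-\chi|_* .
\end{equation}
\end{subequations}
\end{lemma}
\begin{proof}
Rescale $I_n$ to $(0,1]$, and let $Y$ be the interpolating polynomial of degree $\ell+1$, with leading coefficient $m$. The polynomial $\varpi:=\prod_i(t-c_i)$ is orthogonal to $\Pp^{\ell-1}$. Moreover, $Y-m\varpi$ has degree $\ell$, and $Y'-(\ell+1)m\varpi/(t-1)$ has degree less than $\ell$. Therefore
\[
\sum_i\beta_i(Y',Y)_*(c_i)=\int_0^1(Y',Y-m\varpi)_*\,dt=\int_0^1(Y',Y)_*\,dt+(\ell+1)|m|_*^2\int_0^1\frac{\varpi^2}{1-t}\,dt,
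\]
which proves \eqref{eq:R1}. Next, write $Y=\varphi^-+t\psi$ with $\psi\in\Pp^\ell$. Then
\[
\sum_i\beta_ic_i^{-1}(Y',Y-\varphi^-)_*(c_i)=\int_0^1(\psi+t\psi',\psi)_*\,dt=\frac12\int_0^1|\psi|_*^2\,dt+\frac12|\psi(1)|_*^2,
\]
and \eqref{eq:R2} follows by equivalence of norms on $\Pp^\ell$ and Young's inequality. Bound \eqref{eq:R3} is immediate. Since $\dtau$ annihilates constants, \eqref{eq:R3} gives $|(\dtau\varphi)_i|_*\le C\sup|\dot\varphi|_*$. Since $\dtau$ is exact on $\Pp^{\ell+1}$, this implies \eqref{eq:R4}.
\end{proof}

Let $X_h(t)\in\id+V_h$, and split off the discrete part $e_h:=X_h-\id-I_h(X-\id)\in V_h$ of the error. By \eqref{eq:interp} and \eqref{eq:inv}, if $\|e\|\le\delta$, then
\begin{equation}\label{eq:small}
\|e\|_1\lesssim h^{-1}\|e\|+h^k,\qquad\|e\|_\infty\lesssim h,\qquad\|\nabla e\|_\infty\lesssim h^{1/4}.
\end{equation}
The same bounds hold for $\dot e$ if $\|\dot e\|\le\delta$. In that case $\dot A_h$ and $\dot s_h$ are bounded pointwise. In particular, the lemmas of Section~\ref{sec:maps} apply. The next lemma is proved in Appendix~\ref{app}.

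\begin{lemma}[Inf--sup condition and Korn inequality]\label{lem:infsup}
If $\|e\|\le\delta$, then, for all $q\in Q_h$ and $w\in H^1(\Omega_0)^d$,
\[
\|q\|\lesssim\sup_{0\ne v\in V_h}\frac{(q,A_h:\nabla v)}{\|v\|_1},\qquad\|w\|_1^2\lesssim\cV(X_h;w,w)+\|w\|^2 .
\]
\end{lemma}

\subsection{The comparison velocity}
\begin{lemma}[Discrete shifted velocity]\label{lem:comp}
If $\|e(t)\|\le\delta$, there is $\ut(t)\in V_h$, depending only on $t$ and $X_h(t)$, such that
\begin{equation}\label{eq:constraint}
(A_h:\nabla\ut-J_h\tr L,\ q)=0\qquad\forall q\in Q_h,
\end{equation}
and such that $\omega:=\ut-\us$ satisfies $\|\omega\|_1\lesssim\eps+\|e\|$. On a time interval where $X_h$ is $C^1$ and $\|e\|,\|\dot e\|\le\delta$, the function $\ut$ is $C^1$ and $\|\dot\omega\|_1\lesssim\eps+\|e\|+\|\dot e\|$.
\end{lemma}
\begin{proof}
Let $w:=I_h(u+Le_h)$, so that
\[
w-\us=(I_hu-u)+\big(I_h(Le_h)-Le_h\big)+L(e_h-e).
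\]
By \eqref{eq:interp} and \eqref{eq:super}, $\|w-\us\|_1\lesssim\eps+\|e\|$. Since $I_h$ commutes with $\partial_t$, we also have $\|\partial_t(w-\us)\|_1\lesssim\eps+\|e\|+\|\dot e\|$. By \eqref{eq:shift1},
\[
\gamma:=A_h:\nabla w-J_h\tr L=A_h:\big(\nabla(w-\us)+(\nabla L)e\big).
\]
Hence $\|\gamma\|\lesssim\eps+\|e\|$. As $\dot A_h$ is bounded, also $\|\dot\gamma\|\lesssim\eps+\|e\|+\|\dot e\|$.

By Lemma~\ref{lem:infsup}, there is a unique $(r,\lambda)\in V_h\times Q_h$ with
\[
(r,v)_{H^1}+(\lambda,A_h:\nabla v)=0,\qquad(A_h:\nabla r,q)=(\gamma,q)\qquad\forall(v,q)\in V_h\times Q_h,
\]
and $\|r\|_1+\|\lambda\|\lesssim\|\gamma\|$. Differentiating this system in time shows that $\|\dot r\|_1\lesssim\|\dot\gamma\|+\|\dot A_h\|_\infty(\|r\|_1+\|\lambda\|)$. The function $\ut:=w-r$ has the required properties.
\end{proof}

We now define the error variables
\begin{equation}\label{eq:vars}
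z:=u_h-\ut,\qquad\pi:=p_h-I_hp,\qquad\xi:=(g\cdot e+p-I_hp,\ 0),\qquad\sigma:=DW(s_h)-DW(s)+\xi .
\end{equation}
Here $\xi$ and $\sigma$ take values in $\R\times\R^d$, like $s$. By \eqref{eq:interp} and \eqref{eq:hess},
\begin{equation}\label{eq:xi}
\|\xi\|\lesssim\eps+\|e\|,\qquad\|\dot\xi\|\lesssim\eps+\|e\|+\|\dot e\|,\qquad|\zeta|\lesssim|\sigma-\xi|\lesssim|\zeta| .
\end{equation}
With $H:=D^2W(s_h)$, we measure $\by:=(z,\pi,\sigma,\eta,e)$ by
\[
|\by|_t^2:=(\rho_0z,z)+\kappa(\alpha(\kappa p)\pi,\pi)+(H^{-1}\sigma,\sigma)+\langle a(N_h\cdot n)\eta,\eta\rangle+\|e\|^2+\nu\|\nabla e\|^2 ,
\]
where the weights are evaluated at time $t$. The associated bilinear form is denoted by $(\cdot,\cdot)_t$. The weights $\rho_0$, $\alpha(\kappa p)$, $H^{-1}$, and $a(N_h\cdot n)$ are bounded above and below. They are also uniformly Lipschitz in $t$ as long as $\|e\|,\|\dot e\|\le\delta$. Finally, we set
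\[
E_n:=|\by(t_n)|_{t_n}^2+\eps^2,
\]
where $\by(t_0)$ is formed with the initial incoming values.

\subsection{Well-posedness on a time slab}
Fix $n$, and suppose that the method has been solved up to $t_{n-1}$ with $\|e(t_{n-1})\|\le\delta$ and
\begin{equation}\label{eq:ind}
E_{n-1}^{1/2}\le c_\diamond\delta .
\end{equation}
The constant $c_\diamond\le\frac12$ is fixed in Proposition~\ref{prop:slab}. Define
\[
\tn{(v,q)}:=\sup_{I_n}\big(\|v\|+\sqrt\kappa\,\|q\|\big),\qquad
\cB_n:=\big\{(\bar u,\bar p)\in\Pp^\ell(I_n;V_h\times Q_h):\ \tn{(\bar u-u,\bar p-p)}\le\delta/2\big\}.
\]
By \eqref{eq:cfl}, $\cB_n$ contains the interpolant of $(u,p)$. For $(\bar u,\bar p)\in\cB_n$, we put
\[
X_h(t):=X_h(t_{n-1})+\int_{t_{n-1}}^t\bar u\,dt',\qquad\bar\alpha:=\alpha(\kappa\bar p),\qquad\mu:=\tn{(\bar u-u,\bar p-p)},\qquad\Lambda:=E_{n-1}^{1/2}+\mu\le\delta .
\]
Then $\|e\|,\|\dot e\|\le\delta$ on $I_n$. By \eqref{eq:interp} and \eqref{eq:inv}, $\|\kappa(\bar p-p)\|_\infty\lesssim h$, so $\bar\alpha$ is well defined. Throughout $I_n$ we have
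\begin{equation}\label{eq:slab}
\|e\|\le E_{n-1}^{1/2}+\tau_n\mu,\qquad\|e\|_1+\|\dot e\|_1\lesssim\Lambda/h,\qquad\|\zeta\|+\|\sigma\|+\|\eta\|_\Gamma+\sqrt\nu\,\|e\|_1\lesssim\Lambda .
\end{equation}
The first bound is clear, and the second follows from \eqref{eq:small}. The third holds at $t_{n-1}$ by \eqref{eq:xi} and the definition of $E_{n-1}$. It extends to $I_n$ because $\|\dot\zeta\|+\|\dot\eta\|_\Gamma+\|\dot e\|_1\lesssim\Lambda/h$ and $\tau_n\le h$.

We define $\cT(\bar u,\bar p):=(u_h,p_h)$ as the solution of the \emph{linear} problem obtained from \eqref{eq:method} by using this map $X_h$ and by replacing $\alpha(\kappa p_h)$ with $\bar\alpha$. The solutions of \eqref{eq:method} in $\cB_n$ are the fixed points of $\cT$.

\begin{lemma}[Linear problem]\label{lem:lin}
Suppose that $(w,\varphi)\in V_h\times Q_h$ is given at the nodes of $I_n$, with incoming value $(w^-,\varphi^-)$. Suppose also that, at each node and for all $(v,q)\in V_h\times Q_h$,
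\[
\big|(\rho_0\dtau w,v)-(\varphi,A_h:\nabla v)+\nu\cV(X_h;w,v)\big|\le M\|v\|,\qquad
\big|(\kappa\bar\alpha\,\dtau\varphi+A_h:\nabla w,q)\big|\le M\sqrt\kappa\,\|q\| .
\]
Then
\[
\max_i\big(\|w_i\|+\sqrt\kappa\,\|\varphi_i\|\big)\lesssim\|w^-\|+\sqrt\kappa\,\|\varphi^-\|+\tau_nM .
\]
In particular, $\cT$ is well defined.
\end{lemma}
\begin{proof}
Denote the left-hand side by $m$, and set $m_-:=\|w^-\|+\sqrt\kappa\,\|\varphi^-\|$. Take $v=w$ and $q=\varphi$, add the two expressions, and sum over the nodes with weights $\tau_n\beta_i/c_i$. The coupling terms cancel at each node, and the viscous term is nonnegative. At the nodes, $\bar\alpha$ differs from $\alpha(\kappa p(t_{n-1}))$ by $O(h)$ pointwise. Thus \eqref{eq:R2} and \eqref{eq:R3} give
\[
m^2\lesssim m_-^2+h(m+m_-)m+\tau_nMm,
\]
and the bound follows for small $h$. For the homogeneous linear problem we obtain $u_h=0$ and $\kappa p_h=0$, and then $p_h=0$ by Lemma~\ref{lem:infsup}. The square linear system is therefore invertible.
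\end{proof}

\begin{lemma}[Error equations]\label{lem:erreq}
Let $(u_h,p_h)=\cT(\bar u,\bar p)$. At each node, and for all $(v,q)\in V_h\times Q_h$,
\begin{subequations}\label{eq:err}
\begin{align}
\big|(\rho_0\dtau z,v)-(\pi,A_h:\nabla v)+\nu\cV(X_h;z,v)+(\sigma,\cS_hv)+\langle a\eta,v\cdot N_h\rangle\big|&\lesssim\Lambda\big(\|v\|+\sqrt\nu\,\|v\|_1\big),\label{eq:err1}\\
\big|(\kappa\bar\alpha\,\dtau\pi+A_h:\nabla z,q)\big|&\lesssim\kappa\Lambda\|q\| .\label{eq:err2}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
The second component of $\cS v$ does not depend on $X$, and $P=p-\partial_JW$. Subtracting \eqref{eq:weak1} from the discrete momentum equation therefore gives
\begin{align*}
(\rho_0(\dtau u_h-\dot u),v)&+(DW(s_h)-DW(s),\cS_hv)-(p_h-p,A_h:\nabla v)-(P,(A_h-A):\nabla v)\\
&+\nu\big(\cV(X_h;u_h,v)-\cV(X;u,v)\big)=(\rho_0(f(X_h,t)-f(X,t)),v).
\end{align*}
We insert $P=P^0+\nu P^1$ and apply Lemma~\ref{lem:shiftp} to $P^0$. By the definition of $\sigma$, this produces the terms containing $\pi$, $\sigma$, and $\eta$ in \eqref{eq:err1}, up to $O(\Lambda\|v\|)$. The force term is also $O(\Lambda\|v\|)$.

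Since $\ut=u+Le+\omega$, bound \eqref{eq:R4} and Lemma~\ref{lem:comp} yield
\[
\|\dtau\ut-\dot u\|\lesssim\tau^{\ell+1}+\sup_{I_n}\|\partial_t(Le+\omega)\|\lesssim\Lambda .
\]
The remaining terms are $\nu\cV(X_h;\ut-u,v)$, $\nu(\cV(X_h;u,v)-\cV(X;u,v))$, and $\nu(P^1,(A_h-A):\nabla v)$. Each of them is bounded by a multiple of $\nu(\eps+\|e\|_1)\|v\|_1\lesssim\Lambda\sqrt\nu\,\|v\|_1$. This proves \eqref{eq:err1}.

By \eqref{eq:weak2}, $J_h\tr L=(J_h/J)\dot J=-\kappa(J_h/J)\alpha(\kappa p)\dot p$. Hence the discrete pressure equation and \eqref{eq:constraint} give
\[
(\kappa\bar\alpha\,\dtau\pi+A_h:\nabla z,q)=\kappa\big((J_h/J)\alpha(\kappa p)\dot p-\bar\alpha\,\dtau I_hp,\ q\big).
\]
The first argument on the right has $L^2$ norm at most a multiple of $\|\zeta\|+\kappa\|\bar p-p\|+\eps\lesssim\Lambda$. This proves \eqref{eq:err2}.
\end{proof}

\begin{proposition}[Well-posedness on a slab]\label{prop:slab}
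There is $c_\diamond>0$, independent of $c_\star$, such that, under \eqref{eq:cfl} and \eqref{eq:ind}, the method \eqref{eq:method} has exactly one solution in $\cB_n$. This solution satisfies $\Lambda\lesssim E_{n-1}^{1/2}$ and, at the nodes,
\begin{equation}\label{eq:nodal}
\|z\|+\sqrt\kappa\,\|\pi\|\lesssim\Lambda,\qquad\|\pi\|\lesssim\Lambda/\tau_n,\qquad\|\kappa\,\dtau\pi\|_\infty\lesssim1 .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: $\cT$ maps $\cB_n$ into itself.}
By \eqref{eq:err}, \eqref{eq:slab}, and \eqref{eq:inv}, the pair $(z,\pi)$ satisfies the hypotheses of Lemma~\ref{lem:lin} with $M\lesssim\Lambda/h$. Thus, at the nodes,
\begin{equation}\label{eq:zpi}
\|z\|+\sqrt\kappa\,\|\pi\|\lesssim E_{n-1}^{1/2}+(\tau_n/h)\mu .
\end{equation}
Moreover, $\|\ut-u\|\lesssim\eps+\|e\|\lesssim E_{n-1}^{1/2}+\tau_n\mu$. The functions $u$ and $p$ differ from their interpolants in time by $O(\tau^{\ell+1})$, so nodal bounds extend to all of $I_n$. We obtain
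\begin{equation}\label{eq:self}
\tn{(u_h-u,p_h-p)}\le C_1E_{n-1}^{1/2}+C_1(\tau_n/h)\mu
\end{equation}
with some $C_1\ge1$. We choose $c_\diamond:=1/(4C_1)$ and $c_\star\le1/(2C_1)$. Then the right-hand side is at most $\delta/2$. For a fixed point, \eqref{eq:self} gives $\mu\le2C_1E_{n-1}^{1/2}$, and hence $\Lambda\lesssim E_{n-1}^{1/2}$.

\emph{Step 2: \eqref{eq:nodal} holds for every image of $\cT$.}
The first bound is \eqref{eq:zpi}. It implies $\|\dtau z\|\lesssim\Lambda/\tau_n$ by \eqref{eq:R3}, and $\|z\|_1\lesssim\Lambda/h\le\Lambda/\tau_n$. The second bound then follows from \eqref{eq:err1} and the inf--sup condition. Taking $q=\dtau\pi$ in \eqref{eq:err2} gives $\|\kappa\,\dtau\pi\|\lesssim\Lambda/h\le\delta/h$, and the third bound follows from \eqref{eq:inv}. As a consequence, at the nodes,
\begin{equation}\label{eq:linfty}
\|\nabla u_h\|_\infty+\|\kappa\,\dtau p_h\|_\infty+(\tau_n/h)\|p_h\|_\infty\lesssim1 .
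\end{equation}

\emph{Step 3: $\cT$ is a contraction.}
Mark the quantities associated with a second pair in $\cB_n$ by a prime, and let $\Delta:=\tn{(\bar u-\bar u',\bar p-\bar p')}$. Then $\|X_h-X_h'\|_1\lesssim(\tau_n/h)\Delta$. The differences $w:=u_h-u_h'$ and $\varphi:=p_h-p_h'$ have zero incoming values. Subtracting the two linear problems and using \eqref{eq:linfty}, we find
\begin{align*}
\big|(\rho_0\dtau w,v)-(\varphi,A_h:\nabla v)+\nu\cV(X_h;w,v)\big|&\lesssim(1+\|p_h'\|_\infty)\|X_h-X_h'\|_1\|v\|_1\lesssim(\Delta/h)\|v\|,\\
(\kappa\bar\alpha\,\dtau\varphi+A_h:\nabla w,q)&=(\kappa(\bar\alpha'-\bar\alpha)\dtau p_h',q)+((A_h'-A_h):\nabla u_h',q).
\end{align*}
In the second line, the first term on the right is $O(\kappa\|\bar p-\bar p'\|\,\|q\|)=O(\Delta\sqrt\kappa\,\|q\|)$. By Lemma~\ref{lem:infsup}, at each node the second term equals $(A_h:\nabla r,q)$ for some $r\in V_h$ with $\|r\|_1\lesssim(\tau_n/h)\Delta$. We give $r$ the incoming value zero, so that $\|\dtau r\|\lesssim\Delta/h$.

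Lemma~\ref{lem:lin} now applies to $(w-r,\varphi)$ with $M\lesssim\Delta/h$. It yields $\tn{(w,\varphi)}\lesssim(\tau_n/h)\Delta$, so $\cT$ is a contraction for small $c_\star$. Banach's fixed-point theorem concludes the proof. For $\kappa=0$ it is applied to the velocity alone, since $\cT$ does not depend on $\bar p$ in that case.
\end{proof}

\section{Convergence analysis}\label{sec:conv}
Proposition~\ref{prop:slab} allows the error to grow by a fixed factor on each slab. We now improve this factor to $1+C\tau_n$. In this section, $(u_h,p_h)=(\bar u,\bar p)$ is the solution given by that proposition. In particular,
\begin{equation}\label{eq:z}
z=\dot X_h-\us-\omega,\qquad\|\omega\|_1\lesssim\Lambda,\qquad\Lambda^2\lesssim E_{n-1}.
\end{equation}

\subsection{Evolution of the geometric errors}
The next lemma completes \eqref{eq:err} to a symmetric system for $\by$.

\begin{lemma}[Stress, free surface, and position]\label{lem:geo}
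At each node,
\[
\|H^{-1}\dtau\sigma-\cS_hz\|+\|\dtau\eta-z\cdot n\|_\Gamma+\|\dtau e\|\lesssim\Lambda,\qquad\sqrt\nu\,\|\dtau e\|_1\lesssim\Lambda+\sqrt\nu\,\|z\|_1 .
\]
\end{lemma}
\begin{proof}
We use repeatedly that $\dot e=u_h-u$ lies within $O(\tau^{\ell+1})$ of $\Pp^\ell$, in the $W^{1,\infty}$ norm in space.

\emph{Stress.}
Write $\sigma-\xi=\Phi(t,\nabla e)$. At each point $y$, the function $\Phi(t,Z)$ has bounded derivatives up to order three for small matrices $Z$, and $\Phi(t,0)=0$. We have
\[
\dot\sigma-\dot\xi=\partial_t\Phi(t,\nabla e)+\partial_Z\Phi(t,\nabla e)\nabla\dot e .
\]
The time derivative of $\partial_t\Phi(t,\nabla e)$ is $O(|\nabla e|+|\nabla\dot e|)$, because $\partial_t^2\Phi(t,0)=0$. The time derivative of $\partial_Z\Phi(t,\nabla e)$ is $O(1)$, because $\nabla\dot e$ is bounded. Freezing these two coefficients at $t_{n-1}$ shows that the $L^2$ distance of $\dot\sigma-\dot\xi$ from $\Pp^\ell$ is at most a multiple of
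\begin{equation}\label{eq:dist}
\tau^{\ell+1}+\tau_n\sup_{I_n}\big(\|e\|_1+\|\dot e\|_1\big)\lesssim\Lambda .
\end{equation}
Here we used \eqref{eq:slab} and $\tau_n\le h$. Since $\|\dot\xi\|\lesssim\Lambda$, bound \eqref{eq:R4} gives $\|\dtau\sigma-\dot\sigma\|\lesssim\Lambda$. On the other hand,
\[
\dot\sigma=H\dot s_h-D^2W(s)\dot s+\dot\xi=H\dot\zeta+O(|\zeta|)+\dot\xi ,
\]
and $\|\cS_hz-\dot\zeta\|\lesssim\Lambda$ by \eqref{eq:shift2} and \eqref{eq:z}. This proves the bound for $\sigma$.

\emph{Free surface.}
We have $\dot\eta=\dot e\cdot n+e\cdot\dot n$. Freeze $n$ and $e\cdot\dot n$ at $t_{n-1}$. By the trace inequality, the $L^2(\Gamma_0)$ distance of $\dot\eta$ from $\Pp^\ell$ is again bounded by \eqref{eq:dist}. Hence $\|\dtau\eta-\dot\eta\|_\Gamma\lesssim\Lambda$. Moreover, $\|z\cdot n-\dot\eta\|_\Gamma\lesssim\Lambda$ by \eqref{eq:shift3} and \eqref{eq:z}.

\emph{Position.}
By \eqref{eq:R4}, $\|\dtau e-\dot e\|_1\lesssim\tau^{\ell+1}$. It remains to use $\|\dot e\|\le\Lambda$, the identity $\dot e=z+Le+\omega$, and \eqref{eq:slab}.
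\end{proof}

\subsection{A priori error estimates}
\begin{proposition}[One-step estimate]\label{prop:step}
There are $c,C>0$ such that, under \eqref{eq:cfl} and \eqref{eq:ind},
\[
E_n+c\,\nu\tau_n\sum_i\beta_i\|z(t_{n,i})\|_1^2\le(1+C\tau_n)E_{n-1}.
\]
\end{proposition}
\begin{proof}
Fix a node $t$. By \eqref{eq:slab} and \eqref{eq:nodal}, $|\by|_t\lesssim\Lambda$. We compute the terms of $(\dtau\by,\by)_t$ one at a time.

First, \eqref{eq:err1} with $v=z$ gives
\[
(\rho_0\dtau z,z)+\nu\cV(X_h;z,z)=(\pi,A_h:\nabla z)-(\sigma,\cS_hz)-\langle a\eta,z\cdot N_h\rangle+O\big(\Lambda^2+\Lambda\sqrt\nu\,\|z\|_1\big).
\]
By the last bound in \eqref{eq:nodal}, $|\kappa(\bar\alpha-\alpha(\kappa p))\dtau\pi|\lesssim\kappa|p_h-p|$ pointwise. Thus \eqref{eq:err2} with $q=\pi$ gives
\[
\kappa(\alpha(\kappa p)\dtau\pi,\pi)=-(\pi,A_h:\nabla z)+O(\Lambda^2).
\]
By Lemma~\ref{lem:geo},
\begin{align*}
(H^{-1}\dtau\sigma,\sigma)&=(\sigma,\cS_hz)+O(\Lambda^2),\\
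\langle a(N_h\cdot n)\dtau\eta,\eta\rangle&=\langle a(N_h\cdot n)\eta,z\cdot n\rangle+O(\Lambda^2)=\langle a\eta,z\cdot N_h\rangle+O(\Lambda^2),\\
(\dtau e,e)+\nu(\nabla\dtau e,\nabla e)&=O\big(\Lambda^2+\Lambda\sqrt\nu\,\|z\|_1\big).
\end{align*}
The last equality in the second line is Lemma~\ref{lem:bdry}. Indeed, \eqref{eq:inv} and \eqref{eq:small} give $\|z\|_{W^{1,\infty}}\lesssim1$, $\|z\|_\Gamma\lesssim h^{-1/2}\Lambda$, and $\|e\|_\infty+\|\nabla e\|_\infty^2\lesssim h^{1/2}$.

When we add these five relations, the three coupling terms cancel. Korn's and Young's inequalities then yield
\[
(\dtau\by,\by)_t+c\,\nu\|z\|_1^2\lesssim\Lambda^2 .
\]
The weights are Lipschitz in time, and $\tau_n|\dtau\by|_t\lesssim\Lambda$ by \eqref{eq:R3}. We may therefore replace $(\cdot,\cdot)_t$ with $(\cdot,\cdot)_{t_{n-1}}$ in this inequality. Summing over the nodes with weights $\tau_n\beta_i$ and applying \eqref{eq:R1}, we get
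\[
|\by(t_n)|_{t_{n-1}}^2-|\by(t_{n-1})|_{t_{n-1}}^2+2c\,\nu\tau_n\sum_i\beta_i\|z(t_{n,i})\|_1^2\lesssim\tau_n\Lambda^2 .
\]
Finally, $|\by(t_n)|_{t_n}^2=|\by(t_n)|_{t_{n-1}}^2+O(\tau_n\Lambda^2)$ and $\Lambda^2\lesssim E_{n-1}$.
\end{proof}

We can now state the main result. The norms are taken on the reference domain, so the two solutions are compared particle by particle.

\begin{theorem}[Error estimate]\label{thm:main}
Let $d\in\{2,3\}$, $k\ge3$, $\ell\ge0$, and $\kappa,\nu\in[0,1]$. Let the solution of \eqref{eq:model} satisfy Assumption~\ref{asm}. There are $c_\star,C>0$, depending only on $C_*$, $T$, $\Omega_0$, $k$, $\ell$, and the mesh constants, with the following property. If
\[
h\le c_\star,\qquad\tau\le c_\star h,\qquad h^k+\tau^{\ell+1}\le c_\star h^{(2d+5)/4},
\]
then \eqref{eq:method} has exactly one solution that lies in $\cB_n$ for all $n$. The maps $X_h(t)$ are uniformly bi-Lipschitz, and
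\begin{align*}
\sup_{0<t\le T}\Big(\|u-u_h\|&+\|X-X_h\|+\|\rho-\rho_h\|+\|B-B_h\|+\sqrt\kappa\,\|p-p_h\|+\|(X-X_h)\cdot n\|_\Gamma\Big)\\
&+\Big(\nu\int_0^T\|u-u_h\|_1^2\,dt\Big)^{1/2}\le C\,(h^k+\tau^{\ell+1}).
\end{align*}
In addition, $\sup_{I_n}\|p-p_h\|\le C\tau_n^{-1}(h^k+\tau^{\ell+1})$ for every $n$, also when $\kappa=0$.
\end{theorem}
\begin{proof}
At $t=0$ we have $e=0$, $\eta=0$, $\pi=0$, $\sigma=\xi$, and $z=I_hu-u-\omega$. Hence $E_0\le C_0\eps^2$. With $C$ from Proposition~\ref{prop:step}, let $K^2:=C_0\exp(CT)$, and decrease $c_\star$ so that $Kc_\star\le c_\diamond$.

We argue by induction. Suppose that the solution exists up to $t_{n-1}$ and that $E_{n-1}\le C_0\exp(Ct_{n-1})\eps^2$. Then $E_{n-1}^{1/2}\le K\eps\le c_\diamond\delta$, which is \eqref{eq:ind}. Proposition~\ref{prop:slab} extends the solution to $I_n$, uniquely within $\cB_n$, and Proposition~\ref{prop:step} gives $E_n\le C_0\exp(Ct_n)\eps^2$. This closes the induction.

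It follows that $\Lambda\lesssim\eps$ on every slab. The bound for the supremum is then a consequence of the definition of $\mu$, of \eqref{eq:slab}, and of $|\rho-\rho_h|+|B-B_h|\lesssim|\zeta|$.

Summing the inequality of Proposition~\ref{prop:step} over $n$ gives $\nu\sum_n\tau_n\sum_i\beta_i\|z(t_{n,i})\|_1^2\lesssim\eps^2$. At the nodes, $\sqrt\nu\,\|u_h-u\|_1\lesssim\sqrt\nu\,\|z\|_1+\eps$. The Radau rule is exact for squares of polynomials of degree $\ell$, and $u$ differs from its interpolant in time by $O(\tau^{\ell+1})$. This proves the bound for the integral.

The pressure estimate follows from the second bound in \eqref{eq:nodal}. Finally, $X_h=X+e$ is bi-Lipschitz, because $X$ is and $\|\nabla e\|_\infty\lesssim h^{1/4}$.
\end{proof}

\begin{remark}[Fixed speed of sound]
If uniformity in the Mach number is not needed, the whole gas pressure can be placed in $\Pi$. One then deletes $p$, $p_h$, and \eqref{eq:method2}. The proof remains valid with $r=0$ in Lemma~\ref{lem:comp} and with all terms containing $p$ or $\pi$ removed. The resulting method is the Galerkin discretization of Hamilton's principle with pointwise mass conservation. It differs from the spatial discretization of \cite{DKR} in that the entropy, rather than the internal energy, is the thermodynamic variable, and there is no artificial viscosity.
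\end{remark}

\begin{remark}[Scope of the result]
The rate $h^k$ is the approximation order available for $\rho$ and $B$, which involve $\nabla X_h$. For the velocity it is one below the interpolation order, and we do not know whether it is sharp. The theorem does not cover shocks, remeshing, or the degrees $k\le2$. The distortion of the exact flow enters through $C_*$. So do derivatives of the pressure, and hence the method, unlike that of \cite{BGH}, is not pressure-robust.
\end{remark}

\section{The role of the pointwise pressure}\label{sec:instab}
For $\kappa=0$ and $b=0$, the term $DW(s_h)$ vanishes on the exact solution, and it is tempting to omit it. This gives the plain Lagrangian Taylor--Hood method, which we show to be unstable. A related loss of stability of mixed elements is known in incompressible finite elasticity \cite{ABLR}.

Let $d=2$, $k=3$, $\kappa=\nu=0$, $b=0$, and $\rho_0=1$. We take $\Omega_0=(\R/2\mathbb Z)\times(-1,1)$ and $f(x)=(0,-x_2)$. The fluid at rest,
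\[
X=\id,\qquad p=P=\tfrac12(1-y_2^2),
\]
solves \eqref{eq:model} and satisfies Assumption~\ref{asm} with $a=1$. Theorem~\ref{thm:main} therefore applies with $\Pi=\lambda(1-J)$, for any fixed $\lambda>0$. As mesh we use squares of side $h$, with $1/h$ an even integer, cut by diagonals in alternating directions.

Now set $W=0$, and replace $\dtau$ with $\partial_t$ in \eqref{eq:method}. Since $P\in Q_h$, the state above is an exact equilibrium of this semidiscrete method. Let $Z_h:=\{v\in V_h:(\ddiv v,q)=0\ \forall q\in Q_h\}$. For displacements $e(t)\in Z_h$, the linearization about the equilibrium is
\begin{equation}\label{eq:linearized}
(\ddot e,v)+\mathfrak q(e,v)=0\quad\forall v\in Z_h,\qquad
\mathfrak q(e,v):=-(P,\cof\nabla e:\nabla v)-((\nabla^2P)e,v).
\end{equation}

\begin{proposition}[Instability without the pointwise pressure]\label{prop:instab}
There is $c>0$ such that, for all small $h$, problem \eqref{eq:linearized} has a solution $\exp(\lambda_ht)\,e_0$ with $e_0\ne0$ and $\lambda_h\ge c\,h^{-1/2}$.
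\end{proposition}
\begin{proof}
The form $\mathfrak q$ is symmetric. It thus suffices to find $0\ne e\in Z_h$ with $\mathfrak q(e,e)\le-c^2h^{-1}\|e\|^2$. We have $\cof\nabla e:\nabla e=\ddiv(e\ddiv e-(\nabla e)e)$ in the sense of distributions. Two integrations by parts give
\begin{equation}\label{eq:q}
\mathfrak q(e,e)=2(\nabla P\cdot e,\ddiv e)+\langle a\,e\cdot n,e\cdot n\rangle .
\end{equation}

Let $S$ be the triangle with vertices $(\pm1,0)$ and $(0,1)$ in the $(r,s)$ plane, cut into two halves along $r=0$, and let $S_+$ be its right half. With $m:=1-|r|-s$, define
\[
w:=\big(s\,m\,(m-s),\ r\,s\,m\big)\quad\text{on }S,\qquad w:=0\quad\text{elsewhere}.
\]
This field is continuous and piecewise cubic. Its first component is even in $r$ and its second component is odd, so $\ddiv w$ is odd.

Let $q$ be continuous and piecewise quadratic on $S$. The even part of $q$ is orthogonal to $\ddiv w$. On $S_+$, the odd part is a linear combination of $r$, $r^2$, and $rs$. The formula $\int_{S_+}r^is^jm^l=i!\,j!\,l!/(i+j+l+2)!$ gives
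\[
\int_{S_+}w_1=0,\qquad\int_{S_+}rw_1=0,\qquad\int_{S_+}(sw_1+rw_2)=\frac{4-6+2}{720}=0 .
\]
Hence $\int_Sq\ddiv w=-\int_Sw\cdot\nabla q=0$. The same formula gives
\[
\int_Sw_2\ddiv w=2\int_{S_+}rsm\,(s^2-2sm)=\frac{2(6-8)}{5040}=-\frac1{1260}.
\]

Choose a vertex $y^0$ with $-\frac34\le y_2^0\le-\frac12$ such that $y^0+hS$ is the union of two triangles of the mesh. Then $e(y):=w((y-y^0)/h)$ belongs to $Z_h$, vanishes on $\Gamma_0$, and satisfies $\|e\|^2=h^2\int_S|w|^2$. Since $\nabla P=(0,-y_2)$, identity \eqref{eq:q} yields
\[
\mathfrak q(e,e)=\frac{h\,y_2^0}{630}+O(h^2)\le-\frac h{1260}+O(h^2),
\]
which concludes the proof.
\end{proof}

By \eqref{eq:q}, $\mathfrak q$ is nonnegative on solenoidal fields. The instability is therefore purely numerical: it comes from the pressure gradient acting on displacements that are only weakly divergence-free. The pointwise pressure adds $\lambda\|\ddiv e\|^2$ to \eqref{eq:q}, which bounds the form from below by $-\lambda^{-1}\|\nabla P\|_\infty^2\|e\|^2$, uniformly in $h$.

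\appendix
\section{Appendix: Proof of Lemma~\ref{lem:infsup}}\label{app}
By \eqref{eq:small}, $\|F_h-F\|_\infty\lesssim h^{1/4}$. It therefore suffices to prove both bounds with $X$ in place of $X_h$.

\paragraph{Korn inequality.}
The field $\hat w:=F^\top w$ has symmetric gradient $F^\top(\DD_Xw)F+O(|w|)$. Korn's inequality on $\Omega_0$ gives $\|w\|_1\lesssim\|\hat w\|_1\lesssim\|\DD_Xw\|+\|w\|$.

\paragraph{Inf--sup condition.}
We adapt the argument of Bercovier and Pironneau \cite{BP} and Verf\"urth \cite{Verfurth}. Let $q\in Q_h$ have mean value $\bar q$, and let $\Sigma$ be the supremum in the statement, with $A$ in place of $A_h$.

We first work on the affine mesh, with $Y:=X\circ\mathcal G_h$ and $\tilde q:=q\circ\mathcal G_h$. For each edge $E$ that is not contained in the boundary, let $t_E$ be a unit tangent, $m_E$ the midpoint, and $b_E$ the product of the hat functions of the two endpoints. Define
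\[
\tilde v:=-h^2\sum_Eb_E\,(t_E\cdot\nabla\tilde q)\,\partial_{t_E}Y(m_E).
\]
This field is continuous, has piecewise degree $k$, and vanishes on the boundary. It thus defines $v\in V_h$ with $\|v\|_1\lesssim h\|\nabla q\|$. On every simplex that contains $E$, we have $\partial_{t_E}Y(m_E)=(\nabla Y)t_E+O(h)$. Consequently,
\[
(q,A:\nabla v)=-\int\tilde v\cdot(\cof\nabla Y)\nabla\tilde q=h^2\sum_E\int b_E\det(\nabla Y)(t_E\cdot\nabla\tilde q)^2+O(h^3\|\nabla q\|^2).
\]
Each simplex has $d$ edges that meet at an interior vertex, and their directions span $\R^d$ uniformly. For small $h$, the right-hand side is therefore at least $ch^2\|\nabla q\|^2$. This shows that $h\|\nabla q\|\lesssim\Sigma$.

Next, choose $\hat v\in H_0^1(\Omega_0)^d$ with $\ddiv\hat v=q-\bar q$ and $\|\hat v\|_1\lesssim\|q-\bar q\|$. Its Piola transform $v:=J^{-1}F\hat v$ satisfies $A:\nabla v=q-\bar q$ and $\|v\|_1\lesssim\|q-\bar q\|$. The Scott--Zhang interpolant $v_h\in V_h\cap H_0^1(\Omega_0)^d$ of $v$ satisfies $\|v-v_h\|+h\|v_h\|_1\lesssim h\|v\|_1$; see \cite{SZ}. Hence
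\[
\|q-\bar q\|^2=(q,A:\nabla v_h)-(A\nabla q,v-v_h)\lesssim\big(\Sigma+h\|\nabla q\|\big)\|q-\bar q\| ,
\]
so that $\|q-\bar q\|\lesssim\Sigma$.

Finally, fix a smooth field $\hat v^0$ with $\int_{\Omega_0}\ddiv\hat v^0=1$, and let $v^0:=I_h(J^{-1}F\hat v^0)$. Then $\|v^0\|_1\lesssim1$ and $(1,A:\nabla v^0)\ge\frac12$ for small $h$. Testing with $v^0$ gives $|\bar q|\lesssim\Sigma+\|q-\bar q\|\lesssim\Sigma$. \qed

\end{document}
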